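\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\bd}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}

\begin{document}

\title{Global stability of Minkowski space in quadratic gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}\ \ We prove that Minkowski space $\mathbb R^{1+3}$ is nonlinearly stable for the fourth order equations of quadratic (Stelle) gravity, although this theory contains a massive spin-two field of negative energy. The initial data are small, smooth and Kerr outside a compact set, and no symmetry is assumed. We obtain geodesic completeness, pointwise decay, and scattering of the massive fields. The proof also gives the future stability of the Milne models.

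\section{Introduction}

We study the vacuum equations of quadratic gravity for a four-dimensional metric $g$ of signature $(-,+,+,+)$,
\begin{equation}\label{QG}
\Ric-\frac12Rg-\frac{2}{m_2^2}\,\mathrm{Bach}+\frac1{3m_0^2}\Big(g\,\Box R-D^2R+R\,\Ric-\frac14R^2g\Big)=0 .
\end{equation}
Here $m_0,m_2>0$ are arbitrary constants, $D$ is the Levi-Civita connection, $\Box=D^\alpha D_\alpha$, and $\mathrm{Bach}_{\mu\nu}=(D^\alpha D^\beta+\frac12\Ric^{\alpha\beta})\mathrm{Weyl}_{\mu\alpha\nu\beta}$. These are the Euler--Lagrange equations of
\[
\int\Big(R+\frac{1}{6m_0^2}R^2-\frac1{2m_2^2}\mathrm{Weyl}_{\alpha\beta\mu\nu}\mathrm{Weyl}^{\alpha\beta\mu\nu}\Big)\,d\mathrm{vol}_g ;
\]
see \cite{St78,LPPS}. Near a spacelike hypersurface $\Sigma$ we can write $g=-ds^2+q(s)$. An initial data set is a quadruple of smooth symmetric tensors
\begin{equation}\label{data}
(q,\partial_sq,\partial_s^2q,\partial_s^3q)|_\Sigma=(q_0,q_1,q_2,q_3)
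\end{equation}
which satisfies the constraints, namely the four components of \eqref{QG} with a normal index.

Greek indices range over $\{0,1,2,3\}$ and the indices $a,b,c,\dots$ over $\{1,2,3\}$. Repeated indices are summed. The notation $A\lesssim B$ means $A\le CB$, with $C$ independent of time and of the size of the data.

We begin with what is known about \eqref{QG}. Stelle showed that the theory is renormalizable \cite{St77}. He also showed that its linearization at Minkowski space splits into a massless graviton, a scalar of mass $m_0$ and a spin-two field of mass $m_2$ \cite{St78}. The last field has negative energy and is called the ghost. Conservation of energy therefore does not prevent the ghost and the other fields from growing together, and the classical stability of flat space has long been debated. Noakes \cite{No} proved local well-posedness; see also \cite{MS,FHK}. Physical arguments for metastability are given in \cite{Sa}, and stable numerical evolutions are reported in \cite{HL}. Held \cite{He} pointed out that small data theory applies to scalar field models with ghosts. To our knowledge, no global stability theorem for \eqref{QG} has been proved.

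For the Einstein vacuum equations, the stability of Minkowski space is due to Friedrich \cite{Fr} for hyperboloidal data and to Christodoulou--Klainerman \cite{CK} for asymptotically flat data. Lindblad--Rodnianski \cite{LR} gave a proof in wave coordinates, and \cite{Sh} surveys later work. A massive scalar field was included by LeFloch--Ma \cite{LM17,LM24}, Q.~Wang \cite{WQ} and Ionescu--Pausader \cite{IP}, and a massive Dirac field by LeFloch--Ma--Zhang \cite{LMZ}. The result closest to ours is that of LeFloch--Ma on $f(R)$ gravity \cite{LM17,LM23}. It covers the Lagrangian above without the Weyl term, hence without the ghost. For the stability of Milne models in general relativity we refer to \cite{AM,WJ,FW}, and to Wang--Yuan \cite{WY}, who use Gaussian normal coordinates as we do.

The purpose of this paper is to treat the full equation \eqref{QG}. Our starting point is the work of Zhang \cite{Zh} on nondiagonalizable wave-Klein-Gordon systems in two space dimensions.

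We need some notation for the statements. We consider regions $[s_0,\infty)\times\cH$ in which
\begin{equation}\label{gauss}
g=-ds^2+q(s),\qquad q=s^2\gamma,\qquad k=\tfrac12\partial_sq,\qquad \kappa=k-s^{-1}q .
\end{equation}
The interior of a Minkowski light cone has this form, with $\gamma$ hyperbolic and $\kappa=0$. Tensors are measured in orthonormal frames $e_0=\partial_s,e_1,e_2,e_3$ that are parallel along $e_0$. We write $\|\cdot\|_j$ for the $H^j$ norm on $(\cH,\gamma(s))$ and $\Rm$ for the Riemann tensor of $g$. The massive fields are
\begin{equation}\label{Phi}
\Psi=\Ric-\frac16Rg-\frac1{3m_0^2}D^2R,\qquad \Phi=(R,\,DR,\,D^2R,\,\Psi),
\end{equation}
with mass matrix $\m=\mathrm{diag}(m_0,m_0,m_0,m_2)$.

\begin{thm}\label{thm1}
Let $m_0,m_2>0$. There exist an integer $N'$ and $\ep_0>0$ with the following property. Let \eqref{data} be an initial data set on $\mathbb R^3$ which agrees for $|x|\ge1$ with a Boyer--Lindquist slice of a Kerr metric, with mass $M\in\mathbb R$ and rotation parameter $|\mathsf a|\le\frac12$. Assume that
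\[
|M|+\|(q_0-\delta,q_1,q_2,q_3)\|_{C^{N'}(|x|\le1)}\le\ep\le\ep_0 .
\]
Then the data have a smooth globally hyperbolic development solving \eqref{QG} which is future and past causally geodesically complete.

Outside a compact set, the future of the data consists of a part of the Kerr spacetime and a region $[5,\infty)\times\mathbb R^3$ of the form \eqref{gauss}. In the latter,
\begin{equation}\label{decay}
|\Rm|+|\Phi|+|D\Phi|+|\kappa|\lesssim\ep s^{-3/2}.
\end{equation}
Moreover, there are a complete hyperbolic metric $\gamma_\infty$ and a complex field $\Phi_\infty\in L^2\cap L^\infty$, parallel along $e_0$, such that
\begin{equation}\label{scat}
|\gamma-\gamma_\infty|_{\gamma_\infty}\lesssim\ep s^{-1/2},\qquad
\big|\Phi-s^{-3/2}\mathrm{Re}(e^{\ii\m s}\Phi_\infty)\big|\lesssim\ep s^{-2}.
\end{equation}
\end{thm}

The Kerr slice is written in the Cartesian coordinates associated with the oblate spheroidal ones, so that it is Euclidean when $M=0$. Since the masses are arbitrary, the radius $1$ can be replaced by any other radius by scaling. An exact vacuum exterior is also assumed in \cite{LR,LM17}; we do not treat general asymptotically flat ends. Theorem \ref{thm1} is deduced from the next result, which has no support condition.

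\begin{thm}\label{thm2}
Let $m_0,m_2,\iota>0$. There exist an integer $N$ and $\ep_0>0$ with the following property. Consider an initial data set, placed at $s=1$, on a complete oriented three-manifold $(\cH,q_0)$ with injectivity radius at least $\iota$. Suppose that $\kappa,\Rm,\Phi,D_{e_0}\Phi$ initially lie in $H^j$ for every $j$, and that
\begin{equation}\label{small}
\|(\kappa,\Phi)\|_{N+1}+\|(\Rm,D_{e_0}\Phi)\|_N\le\ep\le\ep_0\qquad\text{at }s=1 .
\end{equation}
Then \eqref{QG} has a smooth solution of the form \eqref{gauss} on $[1,\infty)\times\cH$ with these data. It is future causally geodesically complete and satisfies \eqref{decay} and \eqref{scat}.
\end{thm}

In particular, the Milne model over any closed oriented hyperbolic three-manifold is future stable under all small smooth perturbations of its data.

\medskip
\noindent{\bf Difficulties and key ideas.} A model for \eqref{QG} is
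\[
\Box u=v,\qquad \Box v-v=v\,\partial^2u ,
\]
where $u$ stands for the metric and $v$ for $\Phi$. In contrast with the Einstein--Klein--Gordon system, the source of the wave equation is \emph{linear}, and the Klein-Gordon equation contains the curvature. The energy estimate lets $\partial^2u$ grow by a factor $s$ relative to $\partial v$. Since $v$ decays like $s^{-3/2}$, the term $v\,\partial^2u$ then gives only the bound $\exp(C\ep s^{1/2})$. Passing to $u-v$ removes the linear source, but it costs a derivative and cannot be done at top order.

We use the hyperboloidal method of Klainerman \cite{K} together with two devices from \cite{Zh}. The first is to combine the wave and Klein-Gordon equations in one top order energy, with a cubic correction that cancels the off-diagonal terms. The second is to replace one Klein-Gordon factor by its own equation, $v=\Box v-F$, and to absorb the resulting total derivative. The general ideas of normal forms and modified energies are those of \cite{Sha,HITW}.

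Here the two devices must be used at the same time. The substitution is made inside the top order energy, where it turns the undifferentiated factor $v$ into a time derivative. We then construct a bilinear density in the top order curvature and the top order massive field, whose time derivative is a spatial divergence up to acceptable terms (Lemma \ref{lemY}). This gains the missing factor $s^{-1/2}$ with no loss of derivatives. The linear change of unknown is used one order lower, where it controls the second fundamental form.

The outcome is a top order bound $s^p$ with $p$ independent of $N$. For large $N$, interpolation makes this growth harmless at low order, and further transformations give the decay rates. No sign of any nonlinear term is used, which is why the negative energy of the ghost causes no harm.

Section \ref{sP} fixes the notation and reduces \eqref{QG} to a wave-Klein-Gordon system. Section \ref{sL} contains the energy identities and the transformations. Global existence and decay are proved in Section \ref{sG}, and \eqref{scat} in Section \ref{sS}.

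\section{Preliminaries}\label{sP}

\subsection{Notations}

Let $g$ be as in \eqref{gauss}, with $s\ge1$. The frame components of a spacetime tensor $T$ form a list of tensors on $\cH$, with which we identify $T$. We write $\dot T=\partial_sT$ for the derivative of the components; this is $D_{e_0}T$. Let $\nabla$ be the Levi-Civita derivative of $\gamma$, taken in the $\gamma$-orthonormal frame $se_a$. Put
\[
\bd_a=s^{-1}\nabla_a,\qquad \bar\Delta=\bd_a\bd_a,\qquad \|T\|=\|T\|_0,\qquad [T]_m^2=\|\bd T\|^2+\|mT\|^2 .
\]
The $L^2$ product is $\langle\cdot,\cdot\rangle$, and $\nabla^{\le j}T$ is the list of derivatives of order at most $j$.

We denote by $\ell(T)$ and $T*T'$ real-linear and real-bilinear expressions built from $\delta_{ab}$ and $\epsilon_{abc}$, with complex coefficients that are polynomials in $1/s$. Their arguments may be lists. They are parallel for $\nabla$. There are constant matrices $L_b$, the infinitesimal boosts, such that
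\begin{equation}\label{Da}
D_{e_a}T=\bd_aT+k_{ab}L_bT,\qquad k_{ab}=s^{-1}\delta_{ab}+\kappa_{ab}.
\end{equation}

Let $U$ have the algebraic symmetries of a Riemann tensor. Define $\rho_{\beta\nu}=g^{\alpha\mu}U_{\alpha\beta\mu\nu}$, let $J$ be the cyclic sum of $D_\lambda U_{\alpha\beta\mu\nu}$ over $\lambda,\alpha,\beta$, and set
\[
E_{ab}=U_{a0b0},\quad B_{ab}=\tfrac12\epsilon_{acd}U_{cdb0},\quad A_{ab}=\tfrac14\epsilon_{acd}\epsilon_{bef}U_{cdef},\quad W=B+\ii A .
\]
Then $\tr B=0$, $\rho_{00}=\tr E$, $\rho_{b0}=\epsilon_{abc}B_{ca}$ and $\rho_{ab}=(\tr A)\delta_{ab}-A_{ab}-E_{ab}$. It follows that
\begin{equation}\label{alg}
E=-A+\ell(\rho),\qquad B^{T}=B+\ell(\rho),\qquad U=\ell(W,\rho).
\end{equation}
Unless another $U$ is specified, these symbols refer to $U=\Rm$, for which $\rho=\Ric$ and $J=0$. The operators $\curl$, $\dv$ and $\bd\times=s^{-1}\curl$ act on the first index of $W$; thus $(\curl W)_{ab}=\epsilon_{acd}\nabla_cW_{db}$. On $\nabla^jW$ they act on this same index.

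\subsection{Commutators, energy and Sobolev inequalities}

The Riccati, Codazzi and Gauss equations read
\begin{gather}
\dot\kappa+\tfrac2s\kappa+\kappa^2=-E,\label{ric}\\
\curl\kappa=s\,\ell(W),\qquad \dv\kappa=\nabla\tr\kappa+s\,\ell(W),\label{cod}\\
K=K_0+s\,\ell(\kappa)+s^2\kappa*\kappa+s^2\ell(W).\label{gau}
\end{gather}
Here $K$ is the curvature tensor of $\gamma$, and $K_0$ is that of constant curvature $-1$. We also have $[\partial_s,\nabla_a]T=-\kappa_{ab}\nabla_bT+sB*T$. By induction,
\begin{equation}\label{com}
\begin{split}
[\partial_s,\nabla^j]T&=\sum_{n<j}\big(\nabla^n\kappa*\nabla^{j-n}T+\nabla^n(sW)*\nabla^{j-1-n}T\big),\\
[\nabla_a,\nabla^j]T&=\sum_{n<j}\nabla^nK*\nabla^{j-1-n}T,\qquad
[\Delta,\nabla^j]T=\sum_{n\le j}\nabla^nK*\nabla^{j-n}T .
\end{split}
\end{equation}

Put $\vartheta=\|(\kappa,sW)\|_{L^\infty}$. The logarithmic derivative of the volume form of $\gamma$ is $\tr\kappa$, and $\curl$ is symmetric. Hence, for real $b$ and complex $w$,
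\begin{align}
\frac d{ds}\big(\|\dot b\|^2+[b]_\m^2\big)&\le2\langle\ddot b-\bar\Delta b+\m^2b,\dot b\rangle+C\vartheta\big(\|\dot b\|^2+[b]_\m^2\big),\label{enb}\\
\frac d{ds}\|w\|^2&\le2\,\mathrm{Re}\langle\dot w+\ii\,\bd\times w,w\rangle+C\vartheta\|w\|^2 .\label{enw}
\end{align}

Hamilton's inequalities \cite[Section 12]{Ha} state that, for $0<n<j$,
\begin{equation}\label{int}
\|\nabla^nT\|\lesssim\|T\|^{1-\frac nj}\|\nabla^jT\|^{\frac nj},\qquad
\|\nabla^nT\|_{L^{2j/n}}\lesssim\|T\|_{L^\infty}^{1-\frac nj}\|\nabla^jT\|^{\frac nj}.
\end{equation}
The constants do not depend on the metric. The proof is by integration by parts, so it applies on complete manifolds to tensors whose derivatives are bounded and square integrable. By H\"older's inequality, for $n_1+\dots+n_r\le j$,
\begin{equation}\label{moser}
\|\nabla^{n_1}T_1*\cdots*\nabla^{n_r}T_r\|\lesssim\sum_l\|T_l\|_j\prod_{l'\ne l}\|T_{l'}\|_{L^\infty}.
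\end{equation}

Under the assumptions of Theorem \ref{thm2}, $\gamma(1)$ has bounded curvature and injectivity radius at least $\iota$. It therefore satisfies the scalar embeddings $W^{1,2}\subset L^6$ and $W^{1,6}\subset L^\infty$. These pass to any uniformly equivalent metric, and to tensors because $|\nabla|T||\le|\nabla T|$. The frame components of $\partial_s\gamma$ are $2\kappa_{ab}$. So, as long as $\int_1^s\|\kappa\|_{L^\infty}\le1$, we have
\begin{equation}\label{sob}
\|T\|_{L^\infty}\lesssim\|T\|_2 .
\end{equation}

\subsection{The wave-Klein-Gordon system}

Let $g$ solve \eqref{QG}. By \eqref{Phi}, $\Ric=\ell(\Phi)$, and so $\Rm=\ell(W,\Phi)$. Set
\[
P=(\Phi,\ \dot\Phi,\ \bd\Phi,\ \kappa\otimes\Phi).
\]
Then $D\Phi=\ell(P)$ by \eqref{Da}. The letter $Q$ denotes any expression of the form
\[
Q=\Rm*\Phi+D\Phi*\Phi=(W,P)*\Phi ,
\]
where the products in the middle are contractions formed with $g$.

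\begin{lem}\label{lemKG}
We have $\tr_g\Psi=0$, $D^\alpha\Psi_{\alpha\beta}=-\frac1{3m_0^2}\Ric_{\alpha\beta}D^\alpha R$ and $\Box\Phi-\m^2\Phi=Q$. In the frame,
\begin{equation}\label{KG}
\ddot\Phi+\tfrac3s\dot\Phi-\bar\Delta\Phi+\m^2\Phi=s^{-2}\ell(\nabla^{\le1}\Phi)+W*\Phi+\bd\tr\kappa*\Phi+(\kappa,\Phi)*P .
\end{equation}
\end{lem}

\begin{proof}
The trace of \eqref{QG} is $\Box R=m_0^2R$. This gives $\tr_g\Psi=0$ and, with the contracted Bianchi identity, the divergence of $\Psi$.

Now commute $\Box R=m_0^2R$ with $D$ once and twice. The derivatives of curvature that appear are $D\Ric$ and the divergence of $\Rm$, which is also linear in $D\Ric$. Thus $(\Box-m_0^2)D^jR=Q$ for $j=1,2$.

Equation \eqref{QG} can now be written as $m_2^2\Psi=2\,\mathrm{Bach}+Q$. On the other hand,
\[
2\,\mathrm{Bach}=\Box\big(\Ric-\tfrac16Rg\big)-\tfrac13D^2R+\Rm*\Ric=\Box\Psi+Q .
\]
This proves the covariant equation. To obtain \eqref{KG}, expand
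\[
\Box\Phi=-\ddot\Phi-(\tr k)\dot\Phi+(\bd_a+k_{ab}L_b)(\bd_a+k_{ac}L_c)\Phi
\]
and use \eqref{cod} for $\bd_ak_{ab}$.
\end{proof}

Define $(\kappa\odot E)_{ab}=\epsilon_{acd}\epsilon_{bef}\kappa_{ce}E_{df}$. This product is symmetric in its two arguments.

\begin{lem}\label{lemMax}
For any tensor $U$ with the symmetries of a Riemann tensor,
\begin{align}
\dot W+\tfrac3sW+\ii\,\bd\times W&=s^{-1}\ell(\nabla^{\le1}\rho)-\ii\,\kappa\odot E+\kappa*W+\ell(J),\label{Max}\\
\bd_aW_{ab}&=k*U+\ell(J).\label{div}
\end{align}
\end{lem}

\begin{proof}
We have $D_{e_c}e_0=k_{cd}e_d$, and the normal part of $D_{e_c}e_d$ is $k_{cd}e_0$. Hence
\begin{align*}
(D_cU)_{d0b0}&=\bd_cE_{db}-k_{ce}U_{deb0}-k_{ce}U_{d0be},\\
(D_cU)_{d0ef}&=\bd_cU_{d0ef}-k_{cp}U_{dpef}+k_{ce}E_{df}-k_{cf}E_{de}.
\end{align*}
The components $J_{0cdb0}$ and $J_{0cdef}$ give
\[
\dot B_{ab}+\epsilon_{acd}(D_cU)_{d0b0}=\ell(J),\qquad
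\dot A_{ab}+\tfrac12\epsilon_{acd}\epsilon_{bef}(D_cU)_{d0ef}=\ell(J).
\]
Insert $k=s^{-1}\delta+\kappa$ and use $\tr B=0$. The result is
\begin{align*}
\dot B+\tfrac3sB+\bd\times E&=\kappa*B+\ell(J),\\
\dot A+\tfrac2sA+\tfrac1s\big((\tr E)\delta-E\big)+\bd\times B^T+\kappa\odot E&=\kappa*A+\ell(J).
\end{align*}
Now \eqref{Max} follows from \eqref{alg}. The components $J_{123\mu\nu}$ give \eqref{div}.
\end{proof}

It will be useful to split $\tr\kappa$ according to the two masses. Write $\Ric_{00}=\lambda_0(\Phi)+\lambda_2(\Phi)$ with $\lambda_2(\Phi)=\Psi_{00}$. Then $\lambda_\sigma(\m^2\Phi)=m_\sigma^2\lambda_\sigma(\Phi)$ for $\sigma\in\{0,2\}$. Define $X=(X_0,X_2)$ by
\begin{equation}\label{X}
\dot X_\sigma+\tfrac2sX_\sigma=-\lambda_\sigma(\Phi)-\tfrac12|\kappa|^2,\qquad X_\sigma|_{s=1}=\tfrac12\tr\kappa .
\end{equation}
The trace of \eqref{ric} shows that $\tr\kappa=X_0+X_2$.

\subsection{Local theory}

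We use the following result of Noakes \cite{No}; see also \cite{MS}. For data satisfying the constraints, \eqref{QG} is equivalent in wave coordinates to a system
\[
g^{\alpha\beta}\partial_\alpha\partial_\beta Z=\mathcal F(Z,\partial Z).
\]
Here $\mathcal F$ is smooth, and $Z$ consists of $g$, its Ricci curvature and some of their derivatives. The standard theory of such systems \cite[Chapter 6]{Ho} gives three facts, with a fixed integer $N_0$.
\begin{itemize}
\item[(L1)] Smooth data in a coordinate ball have a smooth local development. Its size is bounded below in terms of the $C^{N_0}$ norms of the data and of $q_0^{-1}$. On it, the $C^j$ norm of $g$ is bounded in terms of the $C^{j+N_0}$ norm of the data.
\item[(L2)] The solution in wave coordinates is unique in domains of dependence. In particular, local developments are unique up to isometry.
\item[(L3)] Data that are $\ep$-close to the Minkowski data in $C^{j+N_0}$ give a metric that is $O(\ep)$-close to the Minkowski metric in $C^j$ on any fixed compact truncated cone, if $\ep$ is small.
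\end{itemize}

Call a solution \eqref{gauss} on $[1,S)\times\cH$ \emph{regular} if the following holds on compact $s$-intervals. The metric $\gamma$ is uniformly equivalent to $\gamma(1)$, and all $\nabla$-derivatives of $\kappa,\Rm,\Phi,\dot\Phi$ are bounded in $L^\infty\cap L^2$.

\begin{lem}\label{lemloc}
Let $N\ge N_0+10$. The data in Theorem \ref{thm2} have a regular solution for some $S>1$. If $S<\infty$, $\int_1^S\|\kappa\|_{L^\infty}\le1$ and $\|(\kappa,\Rm,\Phi,\dot\Phi)\|_N$ is bounded on $[1,S)$, then the regular solution extends beyond $S$.
\end{lem}

\begin{proof}
Cover $\cH$ by normal charts of $\gamma(1)$ of a fixed size. The metric and the Christoffel symbols evolve by $\kappa$ and $\nabla\kappa$. So in these charts the data on the slices $s<S$ are uniformly bounded in $C^{N_0+3}$.

By (L1), each slice has local developments of uniform size and with uniform $C^3$ bounds. The normal geodesics therefore give Gaussian coordinates for a uniform time. By (L2) these local solutions fit together, and all their derivatives are bounded uniformly over the charts.

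Finally, regard one factor in each product in \eqref{ric}, \eqref{KG} and \eqref{Max} as a coefficient. These equations then form a homogeneous linear hyperbolic system for $(\Phi,W,\kappa)$, whose coefficients are bounded with all their derivatives. This propagates the $H^j$ bounds.
\end{proof}

\section{Main lemmas}\label{sL}

\subsection{Top order energy identities}

The first lemma pairs a field $w$ of Maxwell type with a wave $b$. Products are tensor products, and the cross product acts on the distinguished index of $w$.

\begin{lem}\label{lemY}
Suppose that $s|\kappa|+s^2|W|\le1$ and
\[
\dot w+\ii\,\bd\times w=f,\qquad \bd_aw_a=f' .
\]
Set $Y=w\dot b-\ii\,\bd b\times w$. Then
\begin{align}
2w\dot b&=Y+\partial_s(bw)-bf+\ii\,\bd\times(bw),\label{Y1}\\
\dot Y&=w(\ddot b-\bar\Delta b)+(f,f')*(\dot b,\bd b)+\ell\big(\bd(w*(\dot b,\bd b))\big)+O\big(s^{-1}|w|(|b|+|\bd b|)\big).\label{Y2}
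\end{align}
\end{lem}

\begin{proof}
For \eqref{Y1}, add $Y$ to $\partial_s(bw)=\dot bw-\ii\,b\,\bd\times w+bf$.

For \eqref{Y2}, note that $[\partial_s,\bd]b$ and $[\bd_a,\bd_c]b$ are $O(s^{-1}(|b|+|\bd b|))$, by \eqref{gau} and \eqref{com}. Up to these commutators,
\[
\dot Y=w\ddot b-\ii\,\bd\times(\dot bw)-\bd b\times(\bd\times w)+\dot bf-\ii\,\bd b\times f .
\]
The $a$-th component of $-\bd b\times(\bd\times w)$ is $\bd_cb\,\bd_cw_a-\bd_cb\,\bd_aw_c$. Again up to a commutator, this equals
\[
-w_a\bar\Delta b-\bd_ab\,f'+\bd_c\big(w_a\bd_cb+w_c\bd_ab\big)-\bd_a\big(w_c\bd_cb\big).\qedhere
\]
\end{proof}

The second lemma estimates the time integral of a Klein-Gordon field without losing a power of $s$.

\begin{lem}\label{lemQ}
Let $m>0$, $\dot y=-\beta+f$ and $\ddot\beta-\bar\Delta\beta+m^2\beta=f'$. Then $\mathcal Q=[y]_m^2-2\langle y,\dot\beta\rangle$ satisfies
\[
\dot{\mathcal Q}\le2[y]_m[f]_m+2\|y\|\|f'\|+2\|\dot y\|\|\dot\beta\|+C\vartheta\big([y]_m^2+\|\dot\beta\|^2\big).
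\]
\end{lem}

\begin{proof}
Differentiating the factor $s^{-2}$ in $[y]_m^2$ gives a negative term. The volume form and $[\partial_s,\nabla]$ give the terms with $\vartheta$. The contribution of $-\beta$ to the derivative of $[y]_m^2$ is
\[
-2\langle y,(m^2-\bar\Delta)\beta\rangle=2\langle y,\ddot\beta\rangle-2\langle y,f'\rangle .
\]
The first term on the right cancels against the derivative of $-2\langle y,\dot\beta\rangle$.
\end{proof}

\subsection{Linear and nonlinear transforms}

We first subtract from $\Rm$ the curvature carried by the massive fields. This is a covariant version of Stelle's decomposition of the linearized theory \cite{St78}. With $D^2$ denoting the symmetrized second derivative, set
\[
h=-\frac2{m_2^2}\Psi-\frac1{3m_0^2}Rg,\qquad
(\mathcal Dh)_{\alpha\beta\mu\nu}=\tfrac12\big(D^2_{\beta\mu}h_{\alpha\nu}+D^2_{\alpha\nu}h_{\beta\mu}-D^2_{\alpha\mu}h_{\beta\nu}-D^2_{\beta\nu}h_{\alpha\mu}\big).
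\]
The tensor $\tilde U=\Rm-\mathcal Dh$ has the symmetries of a Riemann tensor. We denote its associated quantities by $\tilde W,\tilde\rho,\tilde J$.

\begin{lem}\label{lemtilde}
We have
\begin{gather}
\tilde\rho=Q,\qquad \tilde J=D\Rm*\Phi+\Rm*D\Phi,\label{til1}\\
W-\tilde W=s^{-1}\ell(\nabla^{\le1}P)+\kappa*P+Q .\label{til2}
\end{gather}
\end{lem}

\begin{proof}
Up to terms $\Rm*h$, the Ricci contraction of $\mathcal Dh$ is
\[
\tfrac12\big(D_\beta D^\alpha h_{\alpha\nu}+D_\nu D^\alpha h_{\alpha\beta}-\Box h_{\beta\nu}-D^2_{\beta\nu}\tr_gh\big).
\]
By Lemma \ref{lemKG}, the first term of $h$ contributes $\Psi+Q$, and the second contributes $\frac1{3m_0^2}D^2R+\frac16Rg$. Their sum is $\Ric+Q$, so $\tilde\rho=Q$.

If covariant derivatives commuted, $\mathcal Dh$ would satisfy the second Bianchi identity. Thus $\tilde J$ is a sum of commutators of third derivatives of $h$, which has the stated form.

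Lastly, $W-\tilde W$ involves only the components $(\mathcal Dh)_{cd\mu\nu}$. In each of their terms one derivative has the spatial index $c$ or $d$. Move it to the outside, at the cost of $\Rm*h$, and apply \eqref{Da} to $Dh=\ell(P)$. This gives \eqref{til2}.
\end{proof}

Next we use the Klein-Gordon equation to write $\Phi$ as a time derivative. Put
\begin{equation}\label{Theta}
F=\ddot\Phi+\tfrac3s\dot\Phi+\m^2\Phi,\qquad \Theta=-\m^{-2}\dot\Phi,\qquad \Xi=\m^{-2}\big(F-\tfrac3s\dot\Phi\big).
\end{equation}
Then $\Phi=\dot\Theta+\Xi$.

\begin{lem}\label{lemNF}
There are fields $W_1=W+s^{-1}\ell(\nabla^{\le1}\Theta)-\frac\ii2\kappa\odot\kappa$ and $\kappa_1=(\kappa,X)+\ell(\Theta)$ such that
\begin{align}
\dot W_1+\tfrac3sW_1+\ii\,\bd\times W_1&=s^{-2}\ell(\nabla^{\le2}\Theta)+s^{-1}\ell(\nabla^{\le1}\Xi)\notag\\
&\quad+s^{-1}(\kappa,sW)*\nabla^{\le1}(\Theta,\kappa)+\kappa*\kappa*\kappa,\label{W1}\\
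\dot\kappa_1+\tfrac2s\kappa_1&=\ell(W,\Xi,s^{-1}\Theta)+\kappa*\kappa .\label{k1}
\end{align}
\end{lem}

\begin{proof}
In the linear source $s^{-1}\ell(\nabla^{\le1}\Phi)$ of \eqref{Max}, substitute $\Phi=\dot\Theta+\Xi$ and commute $\partial_s$ to the outside with \eqref{com}. For the quadratic source, \eqref{ric} and the symmetry of $\odot$ give
\[
-\kappa\odot E=\tfrac12\partial_s(\kappa\odot\kappa)+\kappa\odot\big(\tfrac2s\kappa+\kappa^2\big).
\]
Absorbing the two time derivatives into $W$ yields \eqref{W1}. The same substitution in \eqref{ric}, where $E=\ell(W,\Phi)$, and in \eqref{X} yields \eqref{k1}.
\end{proof}

\section{Proof of the global existence}\label{sG}

\subsection{Bootstrap assumption}

Consider a regular solution with data as in Theorem \ref{thm2}. Its lower order norm is
\[
\cM(s)=\sup_{1\le\tau\le s}\Big(\tau^{3/2}\|(\Phi,\dot\Phi)(\tau)\|_7+\tau^{3/2}\|(\kappa,X)(\tau)\|_5+\tau^{5/2}\|W(\tau)\|_5\Big).
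\]
We assume that
\begin{equation}\label{boot}
\cM(s)\le\ep_1\qquad\text{on }[1,S).
\end{equation}

\begin{prop}\label{prop}
There is $p>0$, depending only on the masses, with the following property. If $N\ge\max\{N_0+10,\,72(p+4)\}$, if $\ep_1$ is small, and if $\ep\le\ep_1$, then \eqref{boot} implies
\[
\cM(s)\lesssim\ep,\qquad \|(\kappa,\Rm,\Phi,\dot\Phi)\|_N\lesssim\ep s^{p+1}\qquad\text{on }[1,S).
\]
The implied constants do not depend on $\ep_1$ or $S$.
\end{prop}

Constants in $\lesssim$ may depend on $N$ and $\iota$. We write $A\preceq B$ when $A\le CB$ with $C$ depending \emph{only on the masses}.

By continuity, \eqref{sob} holds on $[1,S)$. Thus $\vartheta\lesssim\ep_1s^{-3/2}$, $|K|\lesssim1$, and the hypothesis $s|\kappa|+s^2|W|\le1$ of Lemma \ref{lemY} holds. From \eqref{til2} and \eqref{KG} we also obtain
\begin{equation}\label{lowb}
\|\tilde W\|_2+\|\Xi\|_2\lesssim\cM s^{-5/2},\qquad \|F\|_2\lesssim\cM s^{-3}.
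\end{equation}

The top order unknowns are
\[
b=\nabla^N\Phi,\qquad w=\nabla^NW,\qquad \tilde w=\nabla^{N-1}\tilde W,\qquad y_\sigma=\nabla^NX_\sigma .
\]
With a large constant $C_1\ge1$ to be fixed, we set
\[
\cN=\|\dot b\|+[b]_\m+s^{-1}\|w\|+s^{1/2}\|\tilde w\|+s^{-1/2}\sum_\sigma[y_\sigma]_{m_\sigma}+C_1\cM .
\]
We also need the larger collection of norms
\begin{align*}
\cN_*={}&\|P\|_N+s^{-1}\|W\|_N+s^{1/2}\|(W,\tilde W)\|_{N-1}\\
&+s^{-1/2}\|(\kappa,X)\|_N+s^{-3/2}\|X\|_{N+1}+s^{-2}\|\kappa\|_{N+1}.
\end{align*}

Call a tensor $V$ \emph{admissible} if
\[
\|V\|_{L^\infty}\lesssim\ep_1s^{-3/2}\quad\text{and}\quad\|V\|_{N-1}\lesssim s^{1/2}\cN_* .
\]
By \eqref{boot} and \eqref{lowb}, the following tensors are admissible:
\[
\nabla^{\le1}P,\quad\nabla^{\le1}\kappa,\quad\nabla^{\le1}X,\quad s^{-1}\nabla^2X,\quad sW,\quad s\tilde W,\quad s^{-1/2}\nabla W .
\]
Call a term \emph{good} if it is a sum of products of two or more admissible tensors, carrying at most $N-1$ derivatives in total. By \eqref{moser},
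\begin{equation}\label{good}
\|\text{good term}\|\lesssim\ep_1s^{-1}\cN_* .
\end{equation}
In particular, $s$ times a product of two or more admissible tensors is admissible. By \eqref{ric}, \eqref{gau}, \eqref{com} and \eqref{Max}, so are
\begin{equation}\label{adm}
\dot\kappa,\qquad\partial_s\nabla\Phi,\qquad s^{-1}(K-K_0),\qquad\partial_s(sW)+\ii\curl W .
\end{equation}
By \eqref{com}, $[\partial_s,\nabla^N]T$ is good whenever $T$ and $\nabla T$ are admissible.

\begin{lem}\label{lemN}
If $\ep_1$ is small, then $\cN_*\lesssim\cN$, with a constant independent of $C_1$.
\end{lem}

\begin{proof}
By \eqref{int}, it suffices to bound the $L^2$ norm and the highest derivative in each term of $\cN_*$. The weighted $L^2$ norms are $\lesssim\cM$. The highest derivatives in $\|W\|_N$, $\|\tilde W\|_{N-1}$, $\|X\|_N$ and $\|X\|_{N+1}$ occur in $\cN$. Up to good terms, $\nabla^NP$ consists of $b$, $\dot b$ and $\bd b$. Next, \eqref{til2} gives
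\[
\|W\|_{N-1}\lesssim\|\tilde W\|_{N-1}+s^{-1}\|P\|_N+\ep_1s^{-1}\cN_* .
\]

For $\kappa$ we use the Bochner inequality
\[
\|\nabla T\|^2\le\|\curl T\|^2+\|\dv T\|^2+C\|K\|_{L^\infty}\|T\|^2,
\]
with $T=\nabla^{j-1}\kappa$ and $j\in\{N,N+1\}$. Here $\curl$ and $\dv$ act on an index of $\kappa$. By \eqref{com} and \eqref{adm}, their commutators with $\nabla^{j-1}$ equal $K_0*\nabla^{j-2}\kappa$ plus $s$ times a good term. Hence \eqref{cod} and \eqref{int} give
\[
\|\kappa\|_j\lesssim s\|W\|_{j-1}+\|X\|_j+\|\kappa\|+\ep_1\cN_* .
\]
Together these bounds yield $\cN_*\lesssim\cN+\ep_1\cN_*$.
\end{proof}

\subsection{Estimates of energy up to the top order}

\begin{lem}\label{lemeq}
If $C_1$ is large and $\ep_1$ is small, depending on $N$, then
\begin{align}
\ddot b-\bar\Delta b+\m^2b&=w*\Phi+f_b,&\|f_b\|&\preceq s^{-1}\cN,\label{eqb}\\
\dot w+\ii\,\bd\times w=f_w,\quad\bd_aw_a&=f_w',&\|f_w\|+\|f_w'\|&\preceq\cN,\label{eqw}\\
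\partial_s\tilde w+\ii\,\bd\times\tilde w&=\tilde f,&\|\tilde f\|&\preceq s^{-3/2}\cN,\label{eqt}\\
\dot y_\sigma&=-\lambda_\sigma(b)+f_\sigma,&[f_\sigma]_{m_\sigma}&\preceq s^{-1/2}\cN .\label{eqy}
\end{align}
\end{lem}

\begin{proof}
There are three kinds of terms. The linear terms of the uncommuted equations keep their coefficients, which do not depend on $N$. Nonlinear terms carry a factor $\ep_1$, which absorbs any constant depending on $N$. The remaining terms come from $K_0$ in \eqref{com}. They are
\[
s^{-2}K_0*\nabla^N\Phi,\qquad s^{-1}K_0*\nabla^{N-1}W,\qquad s^{-1}K_0*\nabla^{N-2}\tilde W
\]
in \eqref{eqb}, \eqref{eqw} and \eqref{eqt} respectively. By \eqref{int}, for any constant $C$ there is $C'$ such that $C\|\nabla^jT\|\le\|\nabla^{j+1}T\|+C'\|T\|$. So these three terms are $\preceq s^{-1}\cN$, $\cN$ and $s^{-3/2}\cN$ once $C_1$ is large. We fix such a $C_1$, and check the other terms.

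\emph{Proof of \eqref{eqb}.} Apply $\nabla^N$ to \eqref{KG}. The linear terms $\frac3s\dot b$ and $s^{-2}\ell(\nabla^{\le1}b)$ are $\preceq s^{-1}\cN$. The last two terms of \eqref{KG} give good terms. We have $\nabla^N(W*\Phi)=w*\Phi+\text{good}$, because $\nabla\Phi$ is admissible. By \eqref{gau}, the nonlinear part of $s^{-2}[\Delta,\nabla^N]\Phi$ is also $w*\Phi+\text{good}$. It remains to treat
\[
\ddot b-\nabla^N\ddot\Phi=[\partial_s,\nabla^N]\dot\Phi+\partial_s\big([\partial_s,\nabla^N]\Phi\big).
\]
The first term is good. The commutator in the second is a sum of products of $\kappa$ with $\nabla\Phi$, and of $sW$ with $\Phi$, each carrying $N-1$ derivatives. Move $\partial_s$ next to the undifferentiated factors. By \eqref{com}, this produces only good terms. By \eqref{adm}, the terms left over are also good, except for
\[
\sum_{n<N}\nabla^n\curl W*\nabla^{N-1-n}\Phi=w*\Phi+\text{good}.
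\]

\emph{Proof of \eqref{eqw}.} Apply $\nabla^N$ to \eqref{Max} and \eqref{div}, with $U=\Rm$. The linear terms are $\preceq s^{-1}\|w\|+\|\bd b\|+\|b\|\preceq\cN$. Since $s^{-1/2}\nabla W$ is admissible, each nonlinear term, including those in the commutators, is $s^{1/2}$ times a good term.

\emph{Proof of \eqref{eqt}.} Apply $\nabla^{N-1}$ to \eqref{Max}, with $U=\tilde U$. The linear term $\frac3s\tilde w$ is $\preceq s^{-3/2}\cN$. By \eqref{alg} and \eqref{til1}, $s\tilde U$ is admissible. So the terms $\kappa*\tilde U$ and the nonlinear commutators give $s^{-1}$ times good terms. By \eqref{moser},
\[
s^{-1}\|\tilde\rho\|_N\lesssim\ep_1s^{-5/2}\|(W,P)\|_N\lesssim\ep_1s^{-3/2}\cN .
\]
Finally, \eqref{Da} and \eqref{adm} show that each of $D\Rm,\Rm,D\Phi,\Phi$ is $\lesssim\cN$ in $H^{N-1}$ and $\lesssim\ep_1s^{-3/2}$ in $L^\infty$. Hence $\|\tilde J\|_{N-1}\lesssim\ep_1s^{-3/2}\cN$.

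\emph{Proof of \eqref{eqy}.} By \eqref{X},
\[
f_\sigma=-\tfrac2sy_\sigma-\tfrac12\nabla^N|\kappa|^2+[\partial_s,\nabla^N]X_\sigma .
\]
The first term obeys the stated bound, and the other two are good. By \eqref{moser}, the $L^2$ norm of $\bd$ applied to those two is
\[
\lesssim\ep_1s^{-5/2}\big(\|(\kappa,X)\|_{N+1}+s\|W\|_N\big)\lesssim\ep_1s^{-1/2}\cN .\qedhere
\]
\end{proof}

The term $w*\Phi$ in \eqref{eqb} satisfies only
\begin{equation}\label{bad}
\|w*\Phi\|\lesssim\ep_1s^{-1/2}\cN .
\end{equation}
We remove its contribution to the energy. There is a $\nabla$-parallel linear map $\mathcal T$ such that
\[
\langle w*\Phi,\dot b\rangle=\{\Phi,w\dot b\},\qquad\text{where}\quad\{V,Z\}=\mathrm{Re}\int_\cH\mathcal T(V)\cdot Z .
\]
With $Y$ as in Lemma \ref{lemY}, define the cubic correction
\[
H=\{\Theta,Y\}+\{\Phi,bw\}.
\]

\begin{lem}\label{lemH}
We have $|H|\lesssim\ep_1s^{-1/2}\cN^2$ and $\big|\dot H-2\langle w*\Phi,\dot b\rangle\big|\lesssim\ep_1s^{-1}\cN^2$.
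\end{lem}

\begin{proof}
We have $|\Theta|+|\Phi|\lesssim\ep_1s^{-3/2}$ and $\|Y\|_{L^1}+\|bw\|_{L^1}\lesssim s\cN^2$. This gives the first bound. It also shows that an $s$-derivative falling on the volume form or on $\mathcal T$ contributes $O(\ep_1s^{-3/2}\cN^2)$. Apart from such terms, \eqref{Y1} and $\dot\Theta=\Phi-\Xi$ give
\[
\dot H-2\{\Phi,w\dot b\}=-\{\Xi,Y\}+\{\Phi,\,bf_w-\ii\,\bd\times(bw)\}+\{\dot\Phi,bw\}+\{\Theta,\dot Y\}.
\]
Insert \eqref{Y2} and \eqref{eqb}, and integrate the total $\bd$-derivatives by parts. Four types of terms result.

First, there are products of $w$ and $(b,\dot b,\bd b)$ with one of $\Xi,\bd\Phi,\bd\Theta,s^{-1}\Theta$. These four coefficients are $O(\ep_1s^{-5/2})$, so the terms are $O(\ep_1s^{-3/2}\cN^2)$.

Second, there are the terms containing $f_w$ or $f_w'$. They are $O(\ep_1s^{-3/2}\cN^2)$ by \eqref{eqw}.

Third, by \eqref{eqb} and \eqref{bad},
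\[
|\{\Theta,w(w*\Phi+f_b)\}|\lesssim\ep_1s^{-3/2}\cdot s\cN\cdot s^{-1/2}\cN .
\]

Fourth, there are $\{\dot\Phi,bw\}$ and $\{\Theta,w\,\m^2b\}$. Write $w=\nabla(\nabla^{N-1}W)$ and integrate by parts once. By Lemma \ref{lemN}, both are
\[
\lesssim\ep_1s^{-3/2}\|W\|_{N-1}\|b\|_1\lesssim\ep_1s^{-3/2}\cdot s^{-1/2}\cN\cdot s\cN .\qedhere
\]
\end{proof}

Let $\mathcal Q_\sigma$ be the quantity of Lemma \ref{lemQ} with $y=y_\sigma$, $\beta=\lambda_\sigma(b)$ and $m=m_\sigma$. By \eqref{eqb}, \eqref{eqy} and \eqref{bad}, we have $\|f'\|\preceq s^{-1/2}\cN$ and $\|\dot y\|\preceq\cN$ in that lemma. Therefore
\[
\dot{\mathcal Q}_\sigma\preceq\cN^2,\qquad|\mathcal Q_\sigma|\preceq s\cN^2 .
\]
Define the total energy
\[
\mathcal E=\|\dot b\|^2+[b]_\m^2-H+s^{-2}\|w\|^2+s\|\tilde w\|^2+c\,s^{-1}(\mathcal Q_0+\mathcal Q_2).
\]
Choose $c>0$ small, depending only on the masses, so that the cross terms in $\mathcal Q_\sigma$ are absorbed. For small $\ep_1$ we then have
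\[
\cN^2\preceq\mathcal E+C_1^2\cM^2\preceq\cN^2 .
\]
By \eqref{enb}, \eqref{enw} and Lemmas \ref{lemeq} and \ref{lemH}, $\dot{\mathcal E}\preceq s^{-1}\cN^2$. So there is $p>0$, depending only on the masses, such that
\[
\dot{\mathcal E}\le\frac{2p}s\big(\mathcal E+C_1^2\cM^2\big).
\]
The function $\cM$ is nondecreasing, and $\cN(1)\lesssim\ep$ by \eqref{small} and \eqref{til2}. Gronwall's inequality and Lemma \ref{lemN} give
\begin{equation}\label{top}
\cN_*(s)\lesssim\cM_1(s)\,s^p,\qquad\text{where}\quad\cM_1=\ep+\cM .
\end{equation}

\subsection{Improved estimates of lower order energy}

The list $(\Phi,\dot\Phi,\kappa,sW)$ is $\lesssim\cM s^{-3/2}$ in $L^2$. By \eqref{top}, it is $\lesssim\cM_1s^{p+2}$ in $H^N$. Since $9(p+4)/N\le\frac18$, interpolation gives
\begin{equation}\label{mid}
\|(\Phi,\dot\Phi,\kappa,sW)\|_9\lesssim\cM_1s^{-11/8}.
\end{equation}
By \eqref{gau}, \eqref{com} and \eqref{sob}, it follows that for $1\le j\le7$,
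\begin{equation}\label{lowcom}
\|[\partial_s,\nabla^j]T\|\lesssim s^{-11/8}\|T\|_j,\qquad\|[\nabla_a,\nabla^j]T\|\lesssim\|T\|_{j-1}.
\end{equation}
Set
\[
\cI(s)=\ep+\int_1^s\cM_1(\tau)\tau^{-5/4}\,d\tau .
\]

\emph{The massive fields.} By \eqref{KG} and \eqref{mid}, $\|F\|_7\lesssim\cM_1s^{-11/4}$. The field $u=s^{3/2}\Phi$ satisfies
\begin{equation}\label{ode}
\ddot u+\m^2u=s^{3/2}F+\tfrac34s^{-2}u .
\end{equation}
Differentiate $\|\dot u\|_7^2+\|\m u\|_7^2$. By \eqref{lowcom}, the commutators and the volume form contribute an integrable multiple of this quantity. Gronwall's inequality gives
\begin{equation}\label{l1}
\|(\Phi,\dot\Phi,\Theta)\|_7\lesssim\cI s^{-3/2},\qquad\|\Xi\|_7\lesssim\cI s^{-5/2}+\cM_1s^{-11/4}.
\end{equation}

\emph{The curvature.} By \eqref{mid} and \eqref{l1}, the right side of \eqref{W1} is $\lesssim\cI s^{-7/2}+\cM_1s^{-15/4}$ in $H^5$. For $j\le5$, \eqref{enw} and \eqref{lowcom} yield
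\[
\frac d{ds}\big(s^3\|\nabla^jW_1\|\big)\lesssim s^{-11/8}\big(s^3\|\nabla^jW_1\|\big)+s^2\|W_1\|_{j-1}+\cI s^{-1/2}+\cM_1s^{-3/4}.
\]
The second term is absent when $j=0$. Note that $\int_1^s\cM_1\tau^{-3/4}d\tau\le s^{1/2}\cI(s)$, and that $\cI$ is nondecreasing. Induction on $j$ gives $\|W_1\|_5\lesssim\cI s^{-5/2}$. Undoing the transformation,
\begin{equation}\label{l2}
\|W\|_5\lesssim(\cI+\cM^2)s^{-5/2}.
\end{equation}

\emph{The second fundamental form.} By \eqref{mid}, \eqref{l1} and \eqref{l2}, the right side of \eqref{k1} is $\lesssim(\cI+\cM^2)s^{-5/2}+\cM_1s^{-11/4}$ in $H^5$. Integrating the derivative of $s^2\|\kappa_1\|_5$ in the same way, we get
\begin{equation}\label{l3}
\|(\kappa,X)\|_5\lesssim(\cI+\cM^2)s^{-3/2}.
\end{equation}

Estimates \eqref{l1}--\eqref{l3} show that $\cM\lesssim\cI+\ep_1\cM$. For small $\ep_1$ this means
\[
\cM(s)\lesssim\ep+\int_1^s\cM(\tau)\tau^{-5/4}\,d\tau ,
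\]
so $\cM\lesssim\ep$. Together with \eqref{top}, this proves Proposition \ref{prop}.

Now take $\ep_0$ much smaller than $\ep_1$. Then \eqref{boot} is strictly improved, and by continuity it holds as long as the regular solution exists. Lemma \ref{lemloc} shows that the solution is global. The bound $\cM\lesssim\ep$ gives \eqref{decay}.

It remains to check completeness. Since $s|\kappa|$ is small, $k$ is positive. Along a future directed causal geodesic with tangent $v$, the second affine derivative of $s$ is $-k(v,v)\le0$. Thus $s$ grows at most linearly in the affine parameter. The slices are uniformly complete on bounded $s$-intervals, so $s\to\infty$ along every future inextendible causal curve. Hence the geodesic is future complete. This proves Theorem \ref{thm2}, except for \eqref{scat}.

\subsection{Asymptotically flat data}

We now deduce Theorem \ref{thm1}. Let $N$ be given by Theorem \ref{thm2} for the masses $5m_0,5m_2$ and $\iota=\frac12$. Take $N'=N+N_0+10$.

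Write the Kerr metric in outgoing Kerr--Schild form,
\[
g_{\rm Kerr}=\eta+\frac{2Mr^3}{r^4+\mathsf a^2x_3^2}\,\omega\otimes\omega,\qquad
\omega=dt-\frac{r(x_1dx_1+x_2dx_2)+\mathsf a(x_1dx_2-x_2dx_1)}{r^2+\mathsf a^2}-\frac{x_3dx_3}{r}.
\]
Here $\eta$ is the Minkowski metric and $(x_1^2+x_2^2)/(r^2+\mathsf a^2)+x_3^2/r^2=1$. This metric is Ricci-flat, so it solves \eqref{QG} with $\Phi=0$. The Boyer--Lindquist slice $\Sigma$ is a graph $t=O(|M|\log(2+|x|))$ with slope $O(|M|)$. On compact subsets of $\{|x|\ge1\}$, the change from Boyer--Lindquist coordinates is $O(|M|)$-close to the identity. Let
\[
\cH=\big\{t=\sqrt{25+|x|^2}-4\big\}.
\]
On $\cH$ we have $|x|-t\ge3$ when $|x|\ge12$, and $t<11$ when $|x|\le14$.

By (L3), the solution exists in wave coordinates on $\{0\le t\le12,\ |x|\le40-2t\}$, and it is $O(\ep)$-close to $\eta$ in $C^{N+8}$ there. Consider the points between $\Sigma$ and $\cH$ with $12\le|x|\le14$. Their causal past meets $\Sigma$ only in $\{|x|>2\}$, where the data are Kerr. On this past, the wave coordinates of $g_{\rm Kerr}$ with the same initial values are $O(\ep)$-close to the Kerr--Schild coordinates. By (L2), the two solutions agree in those wave coordinates.

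We may therefore glue them, interpolating between the two coordinate systems with a cutoff. We obtain a solution on a neighborhood of the region $\mathcal R$ between $\Sigma$ and $\cH$. It equals $g_{\rm Kerr}$ for $|x|\ge14$, and it is $O(\ep)$-close to $\eta$ in $C^{N+6}$ for $|x|\le14$.

To estimate the data on $\cH$, write $t+4=\varsigma\cosh\theta$ and $|x|=\varsigma\sinh\theta$, with $\varsigma$ near $5$. We have
\[
\omega=d(t-|x|)-\mathsf a\,\frac{x_1dx_2-x_2dx_1}{|x|^2}+O(|x|^{-2})\,dx,\qquad d(t-|x|)=e^{-\theta}(d\varsigma-\varsigma\,d\theta).
\]
In the orthonormal polar frame of $\eta$ adapted to $(\varsigma,\theta)$, the components of $dx$ are $O(e^\theta)$. The second term of $\omega$ is a one-form on the unit sphere. Thus the components of $\omega$ are $O(e^{-\theta})$, and those of $g_{\rm Kerr}-\eta$ are $Me^{-3\theta}$ times smooth functions of $\varsigma$, $e^{-\theta}$ and $x/|x|$. Covariant differentiation in this frame preserves this form.

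The volume element of $\cH$ is comparable to $\sinh^2\theta\,d\theta$, for which $e^{-3\theta}$ is square integrable. Hence $\cH$ is spacelike and complete, and its metric is uniformly close to the hyperbolic one. After the rescaling $g\mapsto g/25$, its data satisfy the assumptions of Theorem \ref{thm2} with size $O(\ep)$. Attach the resulting solution to $\mathcal R$ along $\cH$. The union is smooth by (L2).

A past inextendible causal curve in the upper region reaches $\cH$. In $\mathcal R$ the metric is uniformly close to $\eta$, so the curve then reaches $\Sigma$. Thus we have constructed a globally hyperbolic future development.

A future inextendible causal geodesic that meets the upper region is complete by Theorem \ref{thm2}. If it stays in $\mathcal R$, then $t\to\infty$ along it, and hence $|x|\to\infty$. It is then eventually in the Kerr region, where $\partial_t$ is a uniformly timelike Killing field. The conserved energy bounds the affine derivative of $t$, so this geodesic is complete too. The past is treated by reversing time. This proves Theorem \ref{thm1}, except for \eqref{scat}.

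\begin{rem}
We indicate how to find data for Theorem \ref{thm1} in which the ghost is excited; this is not used in the proofs. Take $q_1=q_3=0$. Choose $q_2$ so that $R=0$ on $\Sigma$ and the electric Weyl tensor is the $q_0$-traceless part $\mathcal W$ of a prescribed small, even tensor supported in a small ball. The only constraint left is
\[
\mathrm{Scal}(q_0)=4m_2^{-2}\dv\dv\mathcal W+\mathcal W*\Ric(q_0)+\mathcal W*\mathcal W .
\]
Seek $q_0=(1+\chi M/(2|x|))^4\delta+\pi$, where $\chi$ is a radial cutoff vanishing near $0$ and equal to $1$ for $|x|\ge\frac12$, and $\pi$ is even and supported in $\{|x|\le\frac12\}$. An even function of mean zero supported in this ball is a double divergence of a tensor with the same support, by two applications of the Bogovski\u\i\ operator \cite{CM}. The parameter $M$ adjusts the mean. So the linearization in $(M,\pi)$ is onto, and the implicit function theorem applies.
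\end{rem}

\section{Proof of the scattering result}\label{sS}

It suffices to prove \eqref{scat} in the setting of Theorem \ref{thm2}, where $\cM\lesssim\ep$ for all $s$.

The frame components of $\partial_s\gamma$ are $2\kappa_{ab}$, and $|\nabla^{\le3}\kappa|\lesssim\ep s^{-3/2}$. Hence $\gamma(s)$ converges uniformly, at the rate $\ep s^{-1/2}$, to a metric $\gamma_\infty$. This metric is equivalent to $\gamma(1)$, so it is complete. The Christoffel symbols evolve by $\nabla\kappa$, so the convergence also holds in $C^2_{\rm loc}$. By \eqref{gau}, $|K-K_0|\lesssim\ep s^{-1/2}$. Thus $\gamma_\infty$ has constant curvature $-1$.

For the massive fields, let $u=s^{3/2}\Phi$ and $z=u-\ii\m^{-1}\dot u$. By \eqref{ode},
\[
\partial_s\big(e^{-\ii\m s}z\big)=-\ii\m^{-1}e^{-\ii\m s}\big(s^{3/2}F+\tfrac34s^{-2}u\big).
\]
By \eqref{lowb} and \eqref{sob}, the right side is $O(\ep s^{-3/2})$ in $L^2\cap L^\infty$. So the frame components of $e^{-\ii\m s}z$ converge in $L^2\cap L^\infty$ to a limit $\Phi_\infty$, with error $O(\ep s^{-1/2})$. Since $u=\mathrm{Re}\,z$, this is the second estimate in \eqref{scat}. The proofs of Theorems \ref{thm1} and \ref{thm2} are complete.

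\end{document}
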